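\documentclass[12pt]{amsart}

\usepackage{amsfonts, amsthm, amsmath, amssymb}
\usepackage{hyperref}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bz}{\mathbf{z}}

\title{An improved sub-Weyl bound for $GL(2)$ $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $L(1/2+it,F)\ll t^{1/3-1/165+\eps}$ for a holomorphic or Maass newform $F$ of any level.
\end{abstract}

\maketitle

\section{Introduction}

For a holomorphic Hecke cusp form $F$ of level one, the Weyl bound
$$
L(1/2+it,F)\ll t^{1/3+\eps}
$$
is due to Good \cite{Go}. Jutila \cite{Ju1} reproved it by means of Farey fractions and Voronoi summation, Meurman \cite{Me} treated Maass forms, and general level is covered in \cite{BMN} and \cite{Ag}. In a 2018 preprint Munshi \cite{Mu} stated the exponent $1/3-1/1200$ for level one. After the work \cite{HMQ} on shorter exponential sums, Holowinsky, Munshi, Sharma and Streipel \cite{HMSS} obtained $1/3-1/174$, again for level one, by refining the trivial delta method. That is the best exponent we know of in the literature. In this paper we lower the exponent and remove the restriction on the level. We use amplification and decoupling, and we need no result from \cite{Mu} or \cite{HMSS}.

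\begin{theorem}\label{mthm}
Let $F$ be a holomorphic or Maass cuspidal newform of arbitrary level and nebentypus. For $t>1$ and $\eps>0$ we have
$$
L\left(\tfrac12+it,F\right)\ll_{F,\eps} t^{\frac13-\frac1{165}+\eps}=t^{\frac{18}{55}+\eps}.
$$
\end{theorem}

An amplified second moment reduces the theorem to a bound for sums
$$
\sum_{\ell}\sum_{m} w(\ell)A(m-\ell)B(m)\big(\sqrt m+\sqrt\ell\big)^{2it},
$$
in which the amplifier $w$ is short and $A$, $B$ are divisor functions. We treat all three sequences as arbitrary. Two applications of Cauchy's inequality lead to a sum of eight square roots which must be very small. The gain comes from a secondary term in the phase, which is the area of a quadrilateral. When the area is large we save in an oscillatory integral. When it is small we have an extra equation in the counting problem.

Several ideas are borrowed. We amplify as Iwaniec and Sarnak \cite{IS} do, and we bound a period by thickening it, in the spirit of \cite{BR} and \cite{Ve}. Shifted divisor sums of the above type are familiar from the spectral second moment (see \cite{Mo}, \cite{Ju2}). Traces of matrix powers were used for large values by Guth and Maynard \cite{GM}. De Faveri and Pandey \cite{dFP} combine a fourth moment with stationary phase for a cubic perturbation, much as we do in Lemma~\ref{lem:trace}. Following Bourgain \cite{Bou}, we regard pairs of points on a curve as points on a surface. Lemma~\ref{lem:area} is a twisted form of decoupling for surfaces \cite{BD}, and its proof is a high--low argument in the sense of \cite{GMW}. The averaging over translations in Section~\ref{sec:count} is related to a device of Wooley \cite{Wo}. The two deep mean value theorems that we quote are from \cite{BD} and \cite{DGW}.

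The theorem is of course far from the Lindel\"of hypothesis. It is also weaker than the exponent $13/42$ which \cite{Bou} gives for $\zeta^2$. The last remark of the paper says where the argument stops.

\section{The set-up}

Let $F$ have level $q$, nebentypus $\chi$ and normalised Hecke eigenvalues $\lambda_F(n)$. We assume that $t$ is large, and we put
\begin{equation}\label{par}
u=t^{1/55},\qquad K=u^{42},\qquad L=u^{12},\qquad H=u^{10}.
\end{equation}
Implied constants may depend on $F$ and $\eps$, and $\eps$ may change from line to line. We write $e(x)=e^{2\pi ix}$, and $x\sim X$ means $X\le x<2X$. A function of positive variables is \emph{flat} if it and all its derivatives with respect to the logarithms of the variables are $O(1)$. \emph{Negligible} means $O(t^{-A})$ for every $A$. Vectors are measured in the maximum norm.

\begin{Lemma}\label{lem:afe}
To prove Theorem~\ref{mthm} it is enough to show, for every newform $F$, that
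$$
S(M):=\sum_n\lambda_F(n)n^{-1/2+it}V(n/M)\ll u^{18+\eps}
$$
whenever $u^{36}\le M\le t^{1+\eps}$ and $V$ is flat and supported in $[1,2]$.
\end{Lemma}

\begin{proof}
Apply the approximate functional equation \cite[Theorem 5.3, Proposition 5.4]{IK} and a dyadic partition of unity. We obtain $O(\log t)$ sums $S(M)$ attached to the dual form, or their complex conjugates, with $M\le t^{1+\eps}$. For $M<u^{36}$ the Rankin--Selberg bound $S(M)\ll M^{1/2}$ suffices.
\end{proof}

Identify $G=SL(2,\mathbb R)$ with $GL^+(2,\mathbb R)$ modulo positive scalars, and let $\Gamma=\Gamma_0(q)$. Where the lower right entry is positive we use the coordinates
$$
g(x,y,z)=\begin{pmatrix}1&x\\0&1\end{pmatrix}\begin{pmatrix}y&0\\0&1\end{pmatrix}\begin{pmatrix}1&0\\z&1\end{pmatrix},\qquad \mathrm{d}g=\frac{\mathrm{d}x\dd y\dd z}{y^2}.
$$
If $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ has determinant $\ell>0$ and $cx+d>0$, then
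\begin{equation}\label{action}
\gamma\, g(x,y,z)=g\left(\gamma x,\ \frac{\ell y}{(cx+d)^2},\ z+\frac{cy}{cx+d}\right),\qquad \gamma x=\frac{ax+b}{cx+d}.
\end{equation}
Let $\varphi$ be the lift of $F$ to $G$. It satisfies $\varphi(\gamma g)=\bar\chi(a)\varphi(g)$ for $\gamma\in\Gamma$, and it is bounded together with its Lie derivatives. For $n\ge1$ the $n$-th Fourier coefficient of $x\mapsto\varphi(g(x,y,0))$ is $\lambda_F(n)n^{-1/2}W(ny)$. Here $W$ is a Whittaker function, positive on some interval $[y_0,\infty)$.

Fix a non-zero smooth function $U\ge0$ supported in $[y_0,2y_0]$, and a real smooth function $\omega$ supported in $[-1,1]$ with $\int\omega=1$. Put $X=t/M$.

\begin{Lemma}\label{lem:period}
There is a flat function $V_1$, supported in $[1/100,1]$, such that
$$
S(M)=Kt^{-1/2}\int_G\varphi(g)\overline{\Psi(g)}\dd g+O(1),
$$
where $\Psi(g(x,y,z))=x^{it}V_1(x/X)U(My)\omega(Kz)$, and $\Psi=0$ outside the coordinate chart.
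\end{Lemma}

\begin{proof}
The function $W_1(\xi)=\int W(\xi y)U(y)y^{-2}\dd y$ is positive for $\xi\ge1$. Put $V_0=V/W_1$ and $\psi(x)=\int V_0(\xi/M)\xi^{it}e(-\xi x)\dd\xi$. By Fourier inversion,
$$
S(M)=\frac1M\iint\varphi(g(x,y,0))\,\psi(x)U(My)\frac{\mathrm{d}x\dd y}{y^2}.
$$
Unless $x/X\in[1/50,1/2]$, integration by parts gives $\psi(x)\ll M(t+M|x|)^{-A}$. For $x\asymp X$ we write
$$
\psi(x)=\Big(\frac{t}{2\pi x}\Big)^{1+it}\int V_0\Big(\frac{X\zeta}{2\pi x}\Big)e^{it(\log\zeta-\zeta)}\dd\zeta .
$$
By the second derivative test, this integral and its derivatives in $\log x$ are $O(t^{-1/2})$. So we may replace $\psi(x)$ by $Mt^{-1/2}x^{-it}\overline{V_1(x/X)}$ with $V_1$ as stated. Finally $\varphi(g(x,y,z))=\varphi(g(x,y,0))+O(|z|)$. Hence inserting the average over $z$ costs $O(t^{1/2}/K)$.
\end{proof}

For $(\ell,q)=1$ let $\Gamma_\ell$ be the set of integer matrices of determinant $\ell$ with $q\mid c$. We define
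$$
D(\ell)=\frac{K}{\sqrt\ell}\sum_{\gamma\in\Gamma_\ell}\chi(a)I(\gamma),\qquad I(\gamma)=\frac Kt\int_G\Psi(\gamma g)\overline{\Psi(g)}\dd g .
$$

\begin{Lemma}\label{lem:amp}
There are coefficients $|w(\ell)|\le1$, supported on integers in $[L,4L]$ prime to $q$, such that
$$
|S(M)|^2\ll t^\eps\Big(1+L^{-1/2}|D(1)|+L^{-1}\Big|\sum_\ell w(\ell)D(\ell)\Big|\Big).
$$
\end{Lemma}

\begin{proof}
Consider the Poincar\'e series $P(g)=\sum_{\gamma\in\Gamma}\chi(a)\Psi(\gamma g)$ and the Hecke operators $T_\ell f(g)=\ell^{-1/2}\sum_{\gamma\in\Gamma\backslash\Gamma_\ell}\chi(a)f(\gamma g)$. Unfolding gives
$$
\langle\varphi,P\rangle=\int_G\varphi\overline\Psi,\qquad K^2t^{-1}\langle T_\ell P,P\rangle=D(\ell).
$$
Let $p$ run over the primes $p\sim L^{1/2}$. The prime number theorem for $L(s,F\times\bar F)$ gives $\sum|\lambda_F(p)|^2\gg L^{1/2-\eps}$ (see \cite{LWY}). The Rankin--Selberg bound for the adjoint lift \cite{GJ} gives $\sum|\lambda_F(p)|^4\ll L^{1/2+\eps}$. So $\sum|\lambda_F(p)|\gg L^{1/2-\eps}$ by H\"older's inequality.

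Let $\mathcal A=\sum x_pT_p$, where $|x_p|=1$ and $x_p\lambda_F(p)\ge0$. Then
$$
L^{1-\eps}|\langle\varphi,P\rangle|^2\ll|\langle\varphi,\mathcal A^*P\rangle|^2\ll\langle\mathcal A\mathcal A^*P,P\rangle .
$$
Now use $T_p^*=\bar\chi(p)T_p$, the relation $T_pT_{p'}=T_{pp'}+\chi(p)\mathbf 1_{p=p'}$, and Lemma~\ref{lem:period}.
\end{proof}

\section{Stationary phase analysis for the off-diagonal}

Here we evaluate the integrals $I(\gamma)$. The outcome is recorded in Proposition~\ref{prop-1}. Let $L_1\in\{1,L\}$ and $\ell\in[L_1,4L_1]$. By \eqref{action},
\begin{equation}\label{I}
I(\gamma)=\int\Big(\frac{\gamma x}{x}\Big)^{it}V_1\Big(\frac{\gamma x}X\Big)\overline{V_1\Big(\frac xX\Big)}\;\mathcal U\Big(v,\frac{Kc}{M\sqrt\ell}\Big)\frac{\mathrm{d}x}{X},\qquad v=\frac{cx+d}{\sqrt\ell},
\end{equation}
where
$$
\mathcal U(v,s)=\mathbf 1_{v>0}\iint U(y/v^2)U(y)\,\omega(z+sy/v)\omega(z)\frac{\mathrm{d}y\dd z}{y^2}.
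$$
This is a fixed smooth function, supported where $v\asymp1$ and $s\ll1$. Thus $I(\gamma)=0$ unless
\begin{equation}\label{c-range}
(cX)^2\ll L_1t^2/K^2=L_1u^{26}.
\end{equation}
We also note the identities
\begin{equation}\label{ad}
a=c\cdot\gamma x+\sqrt\ell/v,\qquad d=\sqrt\ell\,v-cx .
\end{equation}

\begin{Lemma}\label{lem:small}
For any fixed $R_0$, the matrices with $|c|X\le R_0L_1^{1/2}$ contribute $O(t^\eps)$ to $\sum_{\gamma\in\Gamma_\ell}|I(\gamma)|$.
\end{Lemma}

\begin{proof}
If $c=0$ then $a,d\asymp\sqrt\ell$. The terms with $b=0$ contribute $O(t^\eps)$. For $b\ne0$ the derivative of the phase in $\log x$ is of size $M|b|/\sqrt\ell\gg u^{30}|b|$, and the higher derivatives are no larger. These terms are negligible.

Now let $c\ne0$, and put $R=|c|X/\sqrt\ell\gg u^{-6-\eps}$. By \eqref{ad} we have $a,d\ll\sqrt\ell$. Also $c\ll t^\eps\sqrt\ell$, so the divisor bound leaves $O(t^\eps L)$ matrices. We integrate in $v$, with $|\mathrm{d}x|/X=|\mathrm{d}v|/R$. The amplitude has bounded variation, and
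$$
\frac{\mathrm d}{\mathrm dv}\log\frac{\gamma x}{x}=-\frac{\ell}{c^2v^2x\cdot\gamma x}\Big(\frac{a}{\sqrt\ell}v^2-2v+\frac d{\sqrt\ell}\Big).
$$
The first factor is of size $R^{-2}$. The quadratic has a coefficient $-2$, so the set of $v\asymp1$ where its modulus is at most $\lambda$ has measure $O(\lambda^{1/2})$. On the remaining $O(1)$ intervals we use the first derivative test. Choosing $\lambda=(R^2/t)^{2/3}$ we get
$$
I(\gamma)\ll R^{-1}\big(\lambda^{1/2}+R^2/(t\lambda)\big)\ll (Rt)^{-1/3}\ll u^{-16}.
$$
This is enough, since $L=u^{12}$.
\end{proof}

\begin{Lemma}\label{lem:stat}
Let $\pm c\sim C$, put $N=(CX)^2$, and suppose that $N/L_1$ exceeds a sufficiently large constant. Write $m=-bc$, so that $-ad=m-\ell$. Then $I(\gamma)=0$ unless $\pm a\asymp CX$ and $m\asymp N$. In that range
$$
I(\gamma)=t^{-1/2}(L_1/N)^{1/4}\,|a|^{2it}\big(\sqrt m\pm\sqrt\ell\big)^{-2it}\,G_\pm(|a|,|c|,m,\ell),
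$$
where $G_\pm$ is flat, and is supported where its arguments are of sizes $CX$, $C$, $N$, $L_1$.
\end{Lemma}

\begin{proof}
The first assertion follows from \eqref{ad}. Put $r=c(ax+b)=cv\sqrt\ell\cdot\gamma x$. On the support we have $r=\pm\sqrt{\ell m}\,e^s$ with $s\ll1$. Moreover
$$
x=\frac{m+r}{ac},\qquad v=\frac{\ell+r}{a\sqrt\ell},\qquad \gamma x=\frac{ar}{c(\ell+r)},\qquad
\frac{x}{\gamma x}=\frac{\ell+m\pm2\sqrt{\ell m}\cosh s}{a^2}.
$$
So in the variable $s$ the amplitude in \eqref{I}, including the Jacobian, is $(L_1/N)^{1/2}$ times a flat function of $(e^s,|a|,|c|,m,\ell)$. Define $\sigma$, of the same sign as $s$, by
$$
\ell+m\pm2\sqrt{\ell m}\cosh s=\big(\sqrt m\pm\sqrt\ell\big)^2\exp\big(\pm(L_1/N)^{1/2}\sigma^2\big).
$$
This substitution and its inverse have bounded derivatives, also in $\log m$ and $\log\ell$. The remaining phase $\mp t(L_1/N)^{1/2}\sigma^2$ does not involve $a,c,m,\ell$. The second derivative test therefore saves $t^{1/2}(L_1/N)^{1/4}$ in the integral, and in each of its derivatives with respect to these parameters.
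\end{proof}

Let
\begin{equation}\label{T}
\mathcal T(N)=\sup_{w,A,B}\Big|\sum_{\ell}\sum_{m}w(\ell)A(m-\ell)B(m)\big(\sqrt m+\sqrt\ell\big)^{2it}\Big|,
\end{equation}
where $|w|,|A|,|B|\le1$, $w$ is supported in $[L,4L]$, and $B$ is supported in $[N,2N]$.

\begin{proposition}\label{prop-1}
We have
$$
|S(M)|^2\ll t^\eps\Big(u^{36}+u^{-1/2}\sup_{u^{32}\le N\ll u^{38}}N^{-1/4}\,\mathcal T(N)\Big).
$$
\end{proposition}

\begin{proof}
For $\ell=1$ we have $N\ll u^{26}$ by \eqref{c-range}. Estimating the terms of Lemma~\ref{lem:stat} trivially, we get $D(1)\ll t^\eps K(1+t^{-1/2}u^{39/2})\ll t^\eps K$. So $D(1)$ and the matrices of Lemma~\ref{lem:small} contribute $O(t^\eps KL^{-1/2})=O(u^{36+\eps})$ in Lemma~\ref{lem:amp}.

For the other terms $N\ll u^{38}$. The matrices correspond to triples $(a,c,m)$ with $a\mid m-\ell$ and $q\mid c\mid m$. We separate the variables in $G_\pm$ by Mellin inversion. The sum over $a$ then defines a function of $m-\ell$, and the sum over $c$ a function of $m$. Both are $O(t^\eps)$. The upper sign gives the conjugate of a sum as in \eqref{T}. For the lower sign we use $(\sqrt m-\sqrt\ell)(\sqrt m+\sqrt\ell)=m-\ell$. The factor in front is
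$$
Kt^{-1/2}L^{-5/4}N^{-1/4}=u^{-1/2}N^{-1/4}.
$$
For $N<u^{32}$ the trivial bound $\mathcal T(N)\ll NL$ is sufficient.
\end{proof}

\section{Cauchy for the off-diagonal}

From now on $u^{32}\le N\ll u^{38}$. We put $\varrho=\max(1,u^{38}/N)$, so that $1\le\varrho\le u^6$.

Let $H_1\le H$ be a power of two and let $y\asymp N$ be real. We define a matrix $\mathcal E(y)$ with indices $1\le j,j'\le H$. If $h=j'-j\sim H_1$, its $(j,j')$ entry is
\begin{equation}\label{E}
\sum_\ell w(\ell+h)\overline{w(\ell)}\exp\Big(it\int_j^{j'}\frac{\mathrm{d}\xi}{\sqrt{(y+\xi)(\ell+\xi-j)}}\Big).
\end{equation}
All other entries are zero. We write $\|\mathcal E\|_4^4=\operatorname{tr}(\mathcal E\mathcal E^*\mathcal E\mathcal E^*)$.

\begin{Lemma}\label{lem:cauchy}
We have
$$
\mathcal T(N)^2\ll N^2u^{14}+Nu^{2+\eps}\sup_{w,H_1}\sum_{\substack{y\in\mathbb Z\\ N/2\le y\le2N}}\|\mathcal E(y)\|_4 .
$$
\end{Lemma}

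\begin{proof}
The sum in \eqref{T} equals
$$
\frac1{\lfloor H\rfloor}\sum_y\sum_nA(n)\sum_{1\le j\le H}B(y+j)w(y+j-n)\big(\sqrt{y+j}+\sqrt{y+j-n}\big)^{2it}.
$$
We apply Cauchy's inequality over the $O(NL)$ relevant pairs $(y,n)$ and open the square. The terms $j=j'$ give $O(N^2L^2/H)$. Since
$$
\frac{\partial}{\partial m}\,2\log\big(\sqrt m+\sqrt{m-n}\big)=\frac1{\sqrt{m(m-n)}},
$$
the sum over $n$ for $j'-j\sim H_1$ is exactly \eqref{E}. For each $y$ the resulting quadratic form in $B$ is at most $H$ times the operator norm of $\mathcal E(y)$, hence at most $H\|\mathcal E(y)\|_4$. The terms with $j'<j$ are the complex conjugates.
\end{proof}

Let $\mathcal V$ be the set of points
$$
\bv=(h,\delta)=\big(h,\sqrt{\ell+h}-\sqrt\ell\big),\qquad h\sim H_1,\quad L\le\ell<\ell+h\le4L,
$$
where $h$ and $\ell$ are integers. For $\bv_i=(h_i,\delta_i)$ put
$$
\mathcal Q=(h_1-h_2)(\delta_3-\delta_2)-(\delta_1-\delta_2)(h_3-h_2)+(\delta_1-\delta_2)(\delta_3-\delta_2)(\delta_1+\delta_3).
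$$
Let $\mathcal N(J,\Delta)$ be the number of quadruples in $\mathcal V$ with
\begin{equation}\label{count}
|\bv_1-\bv_2+\bv_3-\bv_4|\le\Delta,\qquad|\mathcal Q|\le J^2L^{-1/2}.
\end{equation}
We call the second inequality the \emph{area condition}. We set
$$
\Delta_J=(J/H)^2L^{-2}=J^2u^{-44}.
$$

\begin{Lemma}\label{lem:trace}
With $y$ as in Lemma~\ref{lem:cauchy}, we have
$$
\sum_y\|\mathcal E(y)\|_4^4\ll 1+Nu^{16+\eps}\varrho^{3/2}\sup_{u^4\le J\ll H}\frac{\mathcal N(J,t^\eps\varrho\Delta_J)}{J}.
$$
\end{Lemma}

\begin{proof}
Put $\Xi=tHL^{-1/2}N^{-3/2}\asymp u^2\varrho^{3/2}$. Differentiation in $y$ multiplies each term of \eqref{E} by $\Xi$ times a flat function of $y$. For $f=\|\mathcal E\|_4^4$ we have $f(y)\le\int_y^{y+1}(f+|f'|)$ and
$$
|f'|\le4\|\mathcal E\|_4^3\|\mathcal E'\|_4\le\Xi\big(3\|\mathcal E\|_4^4+\|\mathcal E'/\Xi\|_4^4\big).
$$
So, at the cost of a factor $\Xi$, we may replace the sum by a smooth integral over $y\asymp N$, provided that we allow flat amplitudes in \eqref{E}.

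Expanding the trace, we obtain closed paths with steps $h_1,-h_2,h_3,-h_4$, each step carrying its own $\ell$. Such a path is given by a starting point, for which there are $O(H)$ choices, and a quadruple in $\mathcal V$ with $h_1-h_2+h_3-h_4=0$. Its phase is $t\int(y+\xi)^{-1/2}\dd\mu(\xi)$. Here $\mu$ is the alternating sum of four measures of the form $(\ell+\xi-j)^{-1/2}\dd\xi$ on $[j,j']$.

One such measure has mass $2\delta\ll HL^{-1/2}$ and first moment $(j+j')\delta-\delta^3/3$. Hence the mass and the first moment of $\mu$ are
$$
\mu_0=2(\delta_1-\delta_2+\delta_3-\delta_4),\qquad\mu_1=\mathcal Q+O(H|\mu_0|).
$$
For the second formula substitute $\delta_4=\delta_1-\delta_2+\delta_3-\mu_0/2$, and use
\begin{equation}\label{cubes}
(\delta_1-\delta_2+\delta_3)^3-\delta_1^3+\delta_2^3-\delta_3^3=3(\delta_1-\delta_2)(\delta_3-\delta_2)(\delta_1+\delta_3).
\end{equation}
Since $tH^3L^{-1/2}N^{-5/2}\le u^{-1}$, the phase differs by a flat function from
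$$
t\mu_0\,y^{-1/2}-\tfrac12t\mu_1\,y^{-3/2}.
$$

Define $J$ by $J^2L^{-1/2}=\max(|\mu_1|,u^2)$. Then $u^4\le J\ll H$. We integrate in the variable $(N/y)^{1/2}$. The second derivative of the displayed phase is of size $t|\mu_1|N^{-3/2}\gg|\mu_1|u^{-2}$. So the integral over $y$ is $O(Nu^4/J)$. By integration by parts it is negligible unless
$$
|\mu_0|\ll t^\eps\big(N^{1/2}t^{-1}+|\mu_1|N^{-1}\big)\ll t^\eps\varrho\Delta_J .
$$
In that case $\mathcal Q\ll J^2L^{-1/2}$. We enlarge $J$ by a constant factor and sum over its dyadic values.
\end{proof}

\section{Removing the area condition}

In this section we trade the area condition for the information that the four points are close together. We use Cauchy's inequality in the following form.

\begin{Lemma}\label{lem:box}
Let two finite families of points in $\mathbb R^n$ be given. Let $\mathfrak B\subset\mathfrak B'$ be boxes centred at the origin with sides parallel to the axes. The number of pairs with one point from each family and difference in $\mathfrak B'$ is
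$$
\ll_n\frac{\operatorname{vol}\mathfrak B'}{\operatorname{vol}\mathfrak B}\,(N_1+N_2),
$$
where $N_i$ counts the ordered pairs from the $i$-th family with difference in $\mathfrak B$.
\end{Lemma}

\begin{proof}
Tile $\mathbb R^n$ by translates of $\frac12\mathfrak B$. Apply $2rs\le r^2+s^2$ to the numbers of points in each pair of tiles that can contribute.
\end{proof}

\begin{Lemma}\label{lem:area}
Let $0<\kappa\le1$, $0<\Delta\le\kappa^2$ and $0\le\theta\le1/100$. Consider quadruples of points $\bv_i=(\alpha_i,\beta_i)$ from a finite subset of $[0,2]^2$ such that $|\bv_1-\bv_2+\bv_3-\bv_4|\le\Delta$. Put $\ba=\bv_1-\bv_2$, $\bb=\bv_3-\bv_2$ and
$$
Q(\bv_1,\bv_2,\bv_3)=\det(\ba,\bb)+\theta(\beta_1-\beta_2)(\beta_3-\beta_2)(\beta_1+\beta_3).
$$
Let $E$ be the number of these quadruples with $|Q|\le\kappa^2$. Let $E_0$ be the number with diameter at most $10\kappa$, with no condition on $Q$. Then $E\ll\kappa^{-2-\eps}E_0$.
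\end{Lemma}

\begin{proof}
Fix a large integer $n$, on which implied constants may depend, and put $k=\lceil(2/\kappa)^{1/n}\rceil$. We subdivide $[0,2]^2$ successively into squares of side $2k^{-j}$ for $1\le j\le n$. All these sides are $\gg\kappa$, and the last is at most $\kappa$. Write $E(\tau_1,\dots,\tau_4)$ for the count with $\bv_i\in\tau_i$. Write $E(\tau)$ and $E_0(\tau)$ for the counts with all four points in $\tau$.

We claim that if a square $\sigma$ of side $kr$ is divided into squares $\tau$ of side $r$, then
\begin{equation}\label{step}
E(\sigma)\ll k^2\log k\sum_{\tau}E(\tau)+k^3(r/\kappa)^2E_0(\sigma).
\end{equation}
Iterating this $n$ times gives $E\ll k(\log k)^n\kappa^{-2}E_0$, and the lemma follows.

To prove the claim, put $\Phi_\pm(\bv,\bv')=\det(\bv,\bv')\pm\theta(\beta^3-\beta'^3)/3$. By \eqref{cubes}, up to errors $O(|\bv_1-\bv_2+\bv_3-\bv_4|)$, we have
\begin{equation}\label{two}
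Q=\Phi_+(\bv_4,\bv_3)-\Phi_+(\bv_1,\bv_2),\qquad Q=\Phi_-(\bv_1,\bv_4)-\Phi_-(\bv_2,\bv_3).
\end{equation}
We apply Lemma~\ref{lem:box} to the points $(\bv-\bv',\Phi_+(\bv,\bv'))$. We take for $\mathfrak B$ a small constant multiple of $[-\Delta,\Delta]^2\times[-\kappa^2,\kappa^2]$, and for $\mathfrak B'$ a large one. This gives
$$
E(\tau_1,\tau_2,\tau_3,\tau_4)\ll E(\tau_1,\tau_2,\tau_2,\tau_1)+E(\tau_4,\tau_3,\tau_3,\tau_4).
$$

Let $\bz_i$ be the centre of $\tau_i$, and put $d(\tau_1,\tau_2)=1+|\bz_1-\bz_2|/r$. The gradient of $Q$ on $\sigma^3$ is $O(kr)$. So the left side vanishes unless $Q(\bz_1,\bz_2,\bz_3)\ll kr^2$. Since $\theta$ is small, one of the two partial derivatives of $Q$ in $\bz_3$ has modulus $\gg|\bz_1-\bz_2|$ throughout $\sigma$. Given $\tau_1$ and $\tau_2$, there are therefore $O(k^2/d(\tau_1,\tau_2))$ choices for $\tau_3$, and then $O(1)$ for $\tau_4$. By the first formula in \eqref{two}, the same holds with the order of the four squares reversed. Thus
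\begin{equation}\label{half}
E(\sigma)\ll\sum_{\tau_1,\tau_2}\frac{k^2}{d(\tau_1,\tau_2)}E(\tau_1,\tau_2,\tau_2,\tau_1).
\end{equation}

Let $\pi(\alpha,\beta)=(\alpha+\theta\beta^2,\beta)$, a bi-Lipschitz map on $[0,2]^2$. For a quadruple counted on the right of \eqref{half} we have $Q=\det(\pi\bz_1-\pi\bz_2,\bb)+O(r|\bb|)$. Hence both $\bb=\bv_3-\bv_2$ and $\bb=\bv_4-\bv_1$ satisfy
\begin{equation}\label{dir}
\det(\pi\bz_1-\pi\bz_2,\bb)\ll r|\bb|+\kappa^2 .
\end{equation}
We apply Lemma~\ref{lem:box} again, now with $\Phi_-$, to the pairs $(\bv_1,\bv_4)\in\tau_1^2$ and $(\bv_2,\bv_3)\in\tau_2^2$ that obey \eqref{dir}. It bounds $E(\tau_1,\tau_2,\tau_2,\tau_1)$ by a constant times the number of quadruples in $E(\tau_1)$ and $E(\tau_2)$ which satisfy \eqref{dir}.

By symmetry we may fix a quadruple counted by $E(\tau_1)$ and sum the weight in \eqref{half} over $\tau_2$. If $|\bb|>\kappa$, then \eqref{dir} places $\pi\bz_2$ within $O(r)$ of a given line through $\pi\bz_1$. There are $O(D)$ such squares with $d(\tau_1,\tau_2)\le D$, so the total weight is $O(k^2\log k)$. This gives the first term of \eqref{step}.

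If $|\bb|\le\kappa$, the total weight is $O(k^3)$, and we drop the condition on $Q$. Now $\bv_3$ is within $\kappa$ of $\bv_2$, and $\bv_4$ is within $2\kappa$ of $\bv_1$. Divide $\tau_1$ into $O((r/\kappa)^2)$ squares of side at most $\kappa$, and fix the two that contain $\bv_1$ and $\bv_2$. Lemma~\ref{lem:box}, applied to the differences $\bv_4-\bv_1$ and $\bv_3-\bv_2$, shows that there are $O((r/\kappa)^2E_0(\tau_1))$ such quadruples in all. This proves \eqref{step}.
\end{proof}

We next record how counts are expressed as norms. Fix a Schwartz function $\eta$ on $\mathbb R^2$ such that $\hat\eta$ is non-negative, supported in $[-1,1]^2$ and positive at $0$. For a finite set $\mathcal S\subset\mathbb R^2$ put
$$
f_{\mathcal S}(\mathbf x)=\eta(\Delta\mathbf x)\sum_{\bv\in\mathcal S}e(\bv\cdot\mathbf x).
$$
Its Fourier transform is supported within $\Delta$ of $\mathcal S$. Expanding the power and using Lemma~\ref{lem:box}, we get
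\begin{equation}\label{norm}
\Delta^2\|f_{\mathcal S}\|_{2s}^{2s}\asymp_s\#\{(\bv_i)\in\mathcal S^{2s}:|\bv_1-\bv_2+\dots-\bv_{2s}|\le\Delta\}.
\end{equation}

For integers $\ell_i,\ell_i'\in[L,4L]$ consider the system
\begin{equation}\label{sys}
\sum_{i=1}^4(-1)^{i-1}(\ell_i'-\ell_i)=0,\qquad\Big|\sum_{i=1}^4(-1)^{i-1}\big(\sqrt{\ell_i'}-\sqrt{\ell_i}\big)\Big|\le\Delta .
\end{equation}
Put $h_i=\ell_i'-\ell_i$ and $J_1=\max(J,L^{1/2})$. Let $\mathcal C(J)$ be the number of solutions with $\Delta=\Delta_J$ and
$$
0<h_i\ll H,\qquad h_i-h_j\ll J,\qquad\ell_i-\ell_j\ll J_1,
$$
where the implied constants are large and absolute.

\begin{Lemma}\label{lem:sector}
For $u^4\le J\ll H$ we have $\mathcal N(J,t^\eps\varrho\Delta_J)\ll t^{2\eps}\varrho\,(L/J_1)^2\,\mathcal C(J)$.
\end{Lemma}

\begin{proof}
Put $\kappa=\min(1,J/H_1)$ and $\Delta=t^\eps\varrho\Delta_J$. We apply Lemma~\ref{lem:area} to the points $(h/H_1,\delta L^{1/2}/H_1)$, with $\theta=H_1/L$. The rescaled tolerance $\Delta L^{1/2}/H_1$ is less than both $\kappa^2$ and $1/H_1$. So $\mathcal N(J,\Delta)$ is $O(\kappa^{-2-\eps})$ times the number of solutions of the first inequality in \eqref{count} with the following two properties. The $h_i$ agree to within $O(J)$, and the slopes $\delta_i/h_i$ agree to within $O(\kappa L^{-1/2})$.

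Each such quadruple lies in a member $\mathcal S$ of a boundedly overlapping family of subsets of $\mathcal V$. These subsets are defined by restricting $h$ and $\delta/h$ to intervals of lengths $O(J)$ and $O(\kappa L^{-1/2})$. In each $\mathcal S$, Lemma~\ref{lem:box} lets us reduce $\Delta$ to $\Delta_J$. The cost is $O(t^\eps\varrho)$, because the equation in the $h_i$ is exact.

Now split $\mathcal S$ into sets $\mathcal S_j$ on which the slope lies within $J_1L^{-3/2}$ of a number $s_j$, the $s_j$ being spaced by this amount. Since $\kappa L\gg JL/H\ge J_1$, the number $\nu$ of these sets is $O(\kappa L/J_1)$. For suitable fixed bump functions $\eta_0$ and $\eta_1$, the Fourier multiplier
$$
\eta_0(h/H_1)\,\eta_1\big((\delta/h-s_j)L^{3/2}/J_1\big)
$$
defines an operator $P_j$ which fixes $f_{\mathcal S_j}$. These multipliers have boundedly overlapping supports. Each arises from one fixed test function by a linear change of variables. So the map $(f_j)\mapsto\sum P_jf_j$ has norm $O(1)$ from $\ell^2(L^2)$ to $L^2$, and norm $O(\nu)$ from $\ell^\infty(L^\infty)$ to $L^\infty$. By interpolation, as in \cite{TVV},
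$$
\|f_{\mathcal S}\|_4^4\ll(\kappa L/J_1)^2\sum_j\|f_{\mathcal S_j}\|_4^4 .
$$
Since $h/\delta=\sqrt\ell+\sqrt{\ell+h}$, the values of $\ell$ in $\mathcal S_j$ agree to within $O(J_1)$. The lemma follows from \eqref{norm}.
\end{proof}

\section{The final counting problem}\label{sec:count}

It remains to bound $\mathcal C(J)$. We count solutions of \eqref{sys} by fixing all differences between the eight variables and letting their mean $x\in\frac18\mathbb Z\cap[L,4L]$ vary. Put
$$
k=\ell_1-\ell_2+\ell_3-\ell_4,\qquad a=\ell_1+\ell_2-\ell_3-\ell_4,\qquad b=\ell_1-\ell_2-\ell_3+\ell_4,
$$
and define $k',a',b'$ from the $\ell_i'$ in the same way. The linear equation says that $k'=k$. Let $h\in\frac14\mathbb Z$ be the mean of the $h_i$. We call $(a,b,a',b',k,h)$ the \emph{shape} of the solution. The shape and $x$ determine the solution.

Put
$$
S_j=\sum_{i=1}^4(-1)^{i-1}\big((\ell_i'-x)^j-(\ell_i-x)^j\big).
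$$
These numbers depend only on the shape. We have $S_1=0$, and direct expansion gives
\begin{equation}\label{S}
\begin{aligned}
2S_2&=4kh+a'b'-ab,\\
\tfrac{16}3S_3&=4h(ab+a'b')+k(a'^2+b'^2-a^2-b^2).
\end{aligned}
\end{equation}
All the shapes below satisfy
\begin{equation}\label{shapes}
a,b,a',b',k\ll L^{1/2},\qquad h\ll H .
\end{equation}
For such shapes, with $h^*=|h|+L^{1/2}$, we have
\begin{equation}\label{S34}
S_3\ll h^*L,\qquad S_4=h^3k+O\big((h^*)^2L\big)\ll (h^*)^2(|S_2|+L).
\end{equation}

\begin{Lemma}\label{lem:sub}
Fix a shape satisfying \eqref{shapes}, and let $\Delta\ll L^{-2}$. Let $n(\Delta)$ be the number of $x$ for which \eqref{sys} holds. Put $\mathcal M_j=|S_j|L^{1/2-j}$, and suppose that $\mathcal M=\max(\mathcal M_2,\mathcal M_3,\mathcal M_4)$ is non-zero. Then
\begin{enumerate}
\item[(i)] $n(\Delta)=0$ unless $S_2\ll h^*$;
\item[(ii)] $n(\Delta)\ll1+L(\Delta/\mathcal M)^{1/2}$;
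\item[(iii)] $n(\Delta)\ll1+L\Delta/\mathcal M$ if $S_2=0$, or if $\mathcal M_4/\mathcal M$ is sufficiently small.
\end{enumerate}
\end{Lemma}

\begin{proof}
Each $S_j$ is a difference of two power sums in four variables of size $O(H)$. By Newton's identities, $S_j\ll_j\sum_{i=2}^4|S_i|H^{j-i}$ for $j\ge5$. So $\mathcal M_j\ll_j\mathcal MH/L$ for these $j$. Also $\mathcal M\gg L^{-7/2}$, as $S_2,S_3,S_4$ have bounded denominators.

We expand the square roots about $x$ to thirty terms, with remainder $O(L^{-9/2})$. In terms of $z=L/x\in[1/4,1]$, the sum of square roots in \eqref{sys} is $z^{3/2}$ times
$$
\pm\tfrac18\mathcal M_2\pm\tfrac1{16}\mathcal M_3z\pm\tfrac5{128}\mathcal M_4z^2+O(\mathcal MH/L).
$$
The bound for the error also holds for its first two derivatives in $z$.

A solution therefore requires $\mathcal M_2\ll\mathcal M_3+\mathcal M_4+\Delta$, and \eqref{S34} gives (i). Next, $[1/4,1]$ splits into $O(1)$ intervals, on each of which the displayed function or one of its first two derivatives has modulus $\gg\mathcal M$. This gives (ii). Under either hypothesis of (iii), the function and its first derivative suffice for this purpose.
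\end{proof}

By the divisor bound, for any given integer $n$, the equation $ab-a'b'=n$ has $O(L^{1+\eps})$ solutions in the range \eqref{shapes}. We use this in the next two lemmas.

\begin{Lemma}\label{lem:thin}
If $u^4\le J\le L^{1/2}$, then $\mathcal C(J)\ll HJL^{3/2+\eps}$.
\end{Lemma}

\begin{proof}
The required bound is $Ju^{28+\eps}$, and we suppress factors $t^\eps$ in this proof. We have \eqref{shapes}, $h>0$ and $a'-a,\,b'-b\ll J$.

Fix the value of $S_2$. If $k\ne0$, then $a,b,a',b'$ determine $k$ and $h$ up to a divisor function, by \eqref{S}. If $k=0$, there are $O(H)$ choices for $h$ and $O(L)$ for the other variables. So the number of shapes with a given $S_2$ is
$$
\ll L(J^2+H)\ll u^{24}.
$$

By parts (i) and (ii) of Lemma~\ref{lem:sub}, the shapes with $S_2\ne0$ contribute
$$
\ll L(J^2+H)\sum_{1\le s\ll H}\Big(1+L\big(\Delta_JL^{3/2}/s\big)^{1/2}\Big)\ll u^{22}J^2+u^{32}+Ju^{28}\ll Ju^{28}.
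$$
By part (iii), those with $S_2=0$ and $S_3\ne0$ contribute
$$
\ll u^{24}\big(1+L^{7/2}\Delta_J\big)\ll J^2u^{22}\ll Ju^{28}.
$$

Finally let $S_2=S_3=0$. If $k\ne0$, we eliminate $h$ from \eqref{S} and obtain
$$
(a^2-k^2)(b^2-k^2)=(a'^2-k^2)(b'^2-k^2).
$$
If the two sides are non-zero, then $a,b,k$ determine the shape up to a divisor function. If they vanish, then one of $a,b$ and one of $a',b'$ is $\pm k$. Either way there are $O(L^{3/2})$ shapes. If $k=0$, then $ab=a'b'=0$ because $h\neq0$, and there are $O(HJL^{1/2})$ shapes. Allowing all $O(L)$ values of $x$, these cases contribute $O(u^{30}+Ju^{28})$.
\end{proof}

For larger $J$ we quote two theorems. The first is the case $\beta=1$ of \cite[Theorem 3.3]{DGW}. It states that
$$
\int_{[0,1]^2\times[-1/n,1/n]}\Big|\sum_{j=1}^ne(jx_1+j^2x_2+j^3x_3)\Big|^{10}\dd\mathbf x\ll n^{4+\eps}.
$$
By H\"older's inequality the mean of the eighth power over this region is $O(n^{4+\eps})$. Hence, by Lemma~\ref{lem:box}, for $Y\ge n$ we have
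\begin{equation}\label{DGW}
\#\Big\{\mathbf j\in\{1,\dots,n\}^8:\ \sum(-1)^ij_i=\sum(-1)^ij_i^2=0,\ \Big|\sum(-1)^ij_i^3\Big|\le Y\Big\}\ll n^{3+\eps}Y.
\end{equation}
Estimates of this kind go back to Bombieri and Iwaniec \cite{BI}.

The second is decoupling for the parabola \cite[Theorem 1.1]{BD}, with exponent $8$. Divide $[0,1]$ into $n$ equal intervals. Suppose that $\hat f_j$ is supported within $O(n^{-2})$ of the arc of $\{(s,s^2)\}$ over the $j$-th interval. Then
\begin{equation}\label{BD}
\Big\|\sum_jf_j\Big\|_8^8\ll n^{1+\eps}\Big(\sum_j\|f_j\|_8^2\Big)^4\le n^{4+\eps}\sum_j\|f_j\|_8^8 .
\end{equation}

\begin{Lemma}\label{lem:short}
Let $\Delta\ll L^{-2}$ and $J_0=L^{1/2-\eps}$. Then \eqref{sys} has $O(L^{5/2+\eps})$ solutions in which all eight variables agree to within $O(J_0)$.
\end{Lemma}

\begin{proof}
Now $h\ll L^{1/2}$. Separating the cases $kh\ne0$ and $kh=0$ in \eqref{S}, we find $O(L^{2+\eps})$ shapes for each value of $S_2$.

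If $S_2\ne0$, then $\mathcal M_4/\mathcal M_2\ll J_0^4L^{-2}=o(1)$. By parts (i) and (iii) of Lemma~\ref{lem:sub}, these shapes contribute
$$
\ll L^{2+\eps}\sum_{1\le s\ll L^{1/2}}\big(1+L^{1/2}/s\big)\ll L^{5/2+2\eps}.
$$

If $S_2=0$, the number of $x$ is $O(1+L^{3/2}/(L^{1/2}+|S_3|))$. Here $S_3$ does not depend on the point about which we expand. So each shape yields $\gg L^{1/2}$ translates counted in \eqref{DGW}, with $n\asymp L^{1/2}$. Hence there are $O(L^{1+\eps}Y)$ shapes with $|S_3|\le Y$, for every $Y\ge L^{1/2}$. Summing over dyadic $Y$ completes the proof.
\end{proof}

\begin{Lemma}\label{lem:thick}
If $L^{1/2}\le J\ll H$, then $\mathcal C(J)\ll HJ^3L^{1/2+\eps}$.
\end{Lemma}

\begin{proof}
There is a boundedly overlapping family of intervals of length $\asymp J$ such that, in every solution, the $\ell_i$ lie in one interval $\tau$ and the $\ell_i'$ in one interval $\tau'$. Each interval has $O(H/J)$ possible partners. Let $\mathcal R(\tau)$ count the solutions of \eqref{sys}, with $\Delta=\Delta_J$, in which all the variables lie in $\tau$. Lemma~\ref{lem:box} gives
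$$
\mathcal C(J)\ll\frac HJ\sum_\tau\mathcal R(\tau).
$$

By \eqref{norm}, $\mathcal R(\tau)\asymp\Delta^2\|f_{\mathcal S}\|_8^8$ with $\mathcal S=\{(\ell,\sqrt\ell):\ell\in\tau\}$. These points lie on an arc of a parabola, which an affine map takes to the standard arc over $[0,1]$. Divide it into $n\asymp J/J_0$ equal pieces. The map takes the $\Delta$-neighbourhood of the arc into a neighbourhood of width $O(\Delta L^{3/2}J^{-2})=O(n^{-2})$. So \eqref{BD} applies. Each piece corresponds to an interval of length $O(J_0)$ for $\ell$. By \eqref{norm} and Lemma~\ref{lem:short} we get
$$
\sum_\tau\mathcal R(\tau)\ll(J/J_0)^{4+\eps}L^{5/2+\eps}\ll J^4L^{1/2+6\eps},
$$
as required.
\end{proof}

The last three sections combine to give the following bound.

\begin{proposition}\label{prop-2}
For $u^{32}\le N\ll u^{38}$ we have $\mathcal T(N)\ll Nu^{8+\eps}\varrho^{5/16}$.
\end{proposition}

\begin{proof}
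Lemmas~\ref{lem:thin} and \ref{lem:thick} show that $\mathcal C(J)\ll HJJ_1^2L^{1/2+\eps}$ for all $u^4\le J\ll H$. By Lemma~\ref{lem:sector},
$$
\mathcal N(J,t^\eps\varrho\Delta_J)\ll t^{3\eps}\varrho HJL^{5/2}=t^{3\eps}\varrho Ju^{40}.
$$
Lemma~\ref{lem:trace} then gives $\sum_y\|\mathcal E(y)\|_4^4\ll Nu^{56+\eps}\varrho^{5/2}$. By H\"older's inequality and Lemma~\ref{lem:cauchy}, $\mathcal T(N)^2\ll N^2u^{16+\eps}\varrho^{5/8}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm}]
Since $N\asymp u^{38}/\varrho$, Proposition~\ref{prop-2} gives
$$
u^{-1/2}N^{-1/4}\,\mathcal T(N)\ll u^{15/2+\eps}N^{3/4}\varrho^{5/16}\ll u^{36+\eps}\varrho^{-7/16}.
$$
So $S(M)\ll u^{18+\eps}$ by Proposition~\ref{prop-1}, and Lemma~\ref{lem:afe} finishes the proof.
\end{proof}

\begin{remark}
At $J=H$ and $\Delta=L^{-2}$ our count has the expected order of magnitude, but our bound does not improve when $\Delta$ is smaller. This is what forces $K=L^{7/2}$ in \eqref{par}. If the expected count were known for smaller $\Delta$, the choice $H=L^{2/3}$, $K=L^{10/3}$ would formally give the exponent $17/52=1/3-1/156$. We have not been able to prove such a count.
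\end{remark}

\end{document}
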